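\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\aaa}{{\mathfrak a}}
\newcommand{\bbb}{{\mathfrak b}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\www}{\widetilde}
\newcommand{\oooo}{\overline}
\newcommand{\paa}{\partial}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\sign}{sign}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remarks}[lemma]{Remarks}
\newtheorem{examples}[lemma]{Examples}
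\newtheorem{notations}[lemma]{Notations}

\begin{document}

\title[Integral monodromy and Newton diagrams]
{The integral monodromy and the Seifert form of the
Newton nondegenerate singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Milnor lattice of an isolated hypersurface singularity carries
the integral monodromy and the Seifert form. For a Newton
nondegenerate singularity both depend only on the Newton diagram.
We determine them over $\Z$, for all diagrams and in all dimensions.
The Milnor lattice is an explicit ideal in a ring which is defined by
a triangulation of the diagram, the monodromy is the multiplication by
a monomial, and the Seifert form is a signed count of lattice points.
This covers every isolated quasihomogeneous singularity. In four or
more variables it gives a complete invariant of the embedded link.
\end{abstract}

\maketitle

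\tableofcontents

\section{Introduction and main result}\label{c1}

\noindent
This paper compares two lattices. One is built from a Newton diagram.
The other is the Milnor lattice of a nondegenerate singularity with
this diagram, together with its monodromy and its Seifert form.
We prove that they are isomorphic. The combinatorial definitions come
first. Throughout, $n\geq 2$ and $N:=\{1,...,n\}$.

\begin{definition}\label{t1.1}
(a) Let $E\subset\Z_{\geq 0}^n$ contain neither $0$ nor a unit vector.
Its {\it Newton diagram} $\Gamma$ is the union of the compact faces of
the convex hull of $E+\R^n_{\geq 0}$. The diagram is {\it convenient}
if it meets each coordinate axis.

\medskip
(b) A {\it triangulation} of a convenient diagram $\Gamma$ is a
simplicial complex $\TT$ with support $\Gamma$ and vertex set
$V\subset\Z^n$ such that each simplex lies in a face of $\Gamma$.
We identify a simplex with its set of vertices, and $\emptyset$ counts
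as a simplex. Each maximal simplex $\sigma$ is a basis of $\R^n$.
The triangulation is {\it coherent} if there is a map
$\lambda:V\to\R$ such that for each maximal $\sigma$ the linear form
$\lambda_\sigma$ which agrees with $\lambda$ on $\sigma$ satisfies
\begin{equation}\label{1.1}
\lambda_\sigma(v)<\lambda(v)\quad\textup{for all }v\in V-\sigma .
\end{equation}

(c) A simplex is {\it interior} if it is not contained in a coordinate
hyperplane.
\end{definition}

Coherent triangulations exist. Generic heights $\lambda_0$ at the
vertices of $\Gamma$ triangulate all faces, and
$\lambda:=\lambda_0-s$ satisfies \eqref{1.1} for a large constant $s$.

\begin{definition}\label{t1.2}
Let $\TT$ be a coherent triangulation with vertex set $V$.

(a) Let $P:=\Z[y_v^{\pm1}\,|\,v\in V]$, with the monomials $y^a$ for
$a\in\Z^V$ and the involution $\oooo{y^a}:=y^{-a}$. Write
$\one:=(1,...,1)\in\Z^V$ and
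$$\iota(m):=(\langle v,m\rangle)_{v\in V}\in\Z^V\ \textup{ for }m\in\Z^n,
\qquad u_A:=\prod_{v\in A}(1-y_v)\ \textup{ for }A\subset V.$$
Define two ideals in $P$,
\begin{align*}
\aaa&:=(y^{\iota(m)}-1\,|\,m\in\Z^n)+(u_A\,|\,A\subset V,\ A\notin\TT),\\
\bbb&:=(u_A\,|\,A\in\TT\textup{ interior}).
\end{align*}
Both are invariant under the involution. Put
$$R:=P/\aaa\qquad\textup{and}\qquad H_\TT:=(\aaa+\bbb)/\aaa\subset R.$$

(b) Define $\Z$-linear maps $\eps:P\to\Z$ and $\chi:\bbb\to\Z$ by
\begin{equation}\label{1.2}
\eps(y^a):=\sum_{\tau\in\TT:\ a_v>0\ \forall\,v\in\tau}(-1)^{|\tau|},
\qquad \chi(p):=\sum_{m\in\Z^n}\eps(y^{\iota(m)}p).
\end{equation}
By Lemma \ref{t2.3}, the second sum has only finitely many nonzero
terms, and $(p,q)\mapsto\chi(p\,\oooo q)$ for $p,q\in\bbb$ induces a
bilinear form on $H_\TT$.
\end{definition}

Let $f=\sum_m f_mx^m\in\C\{x_1,...,x_n\}$ vanish to order at least 2.
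Its Newton diagram $\Gamma$ is that of the set $\{m\,|\,f_m\neq0\}$.
It is {\it nondegenerate} if for no face $\gamma$ of $\Gamma$ the
polynomial $\sum_{m\in\gamma}f_mx^m$ has a critical point in
$(\C^*)^n$. If $\Gamma$ is also convenient, the singularity of $f$ is
isolated \cite{Ko76}.

For an isolated singularity and a small sphere $\Sph\subset\C^n$
around $0$, the sets
$$F_\phi:=\{x\in\Sph\,|\,f(x)\in e^{2\pi i\phi}\cdot\R_{>0}\}
\qquad(\phi\in\R)$$
are the fibers of the Milnor fibration \cite{Mi68}. The {\it Milnor
lattice} $H_{Mil}:=H_{n-1}(F_0,\Z)$ has finite rank $\mu$. Denote by
$b_\phi\in H_{n-1}(F_\phi,\Z)$ the parallel transport of $b\in H_{Mil}$.
The {\it monodromy} and the {\it Seifert form} are
$$h_{Mil}(b):=b_1,\qquad L(a,b):=\pm\lk(a,b_{1/2}),$$
where $\lk$ is the linking number in $\Sph$. We fix the sign, which
depends only on $n$, so that $L$ is positive for $x_1^2+...+x_n^2$.
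The form $L$ is unimodular \cite[section 2]{AGV88}.

Arnold asked which invariants of a singularity can be computed from its
Newton diagram \cite[problems 1968-2 and 1975-21]{Ar04}. There are
answers for the Milnor number \cite{Ko76}, the characteristic
polynomial \cite{Va76}, the spectrum \cite{Sa88} and the Jordan normal
form of the monodromy \cite{MT14}\cite{Sp17}. They do not see the
lattice. Over $\Z$ we know of formulas only for special diagrams. Pham
treated sums of powers \cite{Ph65}. For the chain type singularities
the monodromy is due to Orlik and Randell \cite{OR77} and the Seifert
form to Varolgunes \cite{Vr20}. Hertling and Mase determined the
monodromy for the cycle type singularities \cite{HM22a}, building on
Cooper \cite{Co82}, and for sums of chain and cycle type singularities
\cite{HM22b}. Our main result covers all diagrams.

\begin{theorem}\label{t1.3}
Let $f$ be nondegenerate with a convenient Newton diagram $\Gamma$, and
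let $\TT$ be any coherent triangulation of $\Gamma$. Then there is an
isomorphism $\Phi:H_\TT\to H_{Mil}$ of $\Z$-modules with
$$h_{Mil}(\Phi(p))=\Phi(y^{\one}p)\qquad\textup{and}\qquad
L(\Phi(p),\Phi(q))=\chi(p\,\oooo q).$$
\end{theorem}

The proof also shows that $H_\TT$ is spanned over $\Z$ by the finitely
many explicit elements $p_{\sigma,a}$ in \eqref{2.1}. So a Seifert
matrix is obtained by evaluating \eqref{1.2} on them and dividing out
the kernel of the resulting matrix.

\begin{corollary}\label{t1.4}
(a) Let $f$ be an isolated quasihomogeneous singularity of weighted
degree $1$ with weights $w_1,...,w_n\in(0,1)$. Then the conclusion of
Theorem \ref{t1.3} holds for $f$, with the convenient Newton diagram
$\Gamma_w$ of the set $\{m\in\Z^n_{\geq0}\,|\,\sum_jw_jm_j\geq1\}$.

(b) Let $f$ be a nondegenerate isolated singularity whose diagram is
not convenient. Then the conclusion holds with the diagram of
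$f+\sum_jc_jx_j^{k}$, for $k>\mu+1$ and generic $c_j$.

(c) In all these cases, let $K=f^{-1}(0)\cap\Sph$ be the link.
For $n\geq 3$,
$$H_{n-2}(K,\Z)\cong H_\TT/(1-y^\one)H_\TT .$$
For $n\geq4$, two such singularities have isotopic oriented links
$K\subset\Sph$ if and only if their lattices $H_\TT$ with the forms
$\chi(p\,\oooo q)$ are isometric.
\end{corollary}

Our proof shares its starting point with \cite{Co82} and \cite{HM22a}:
cycles in the Milnor fiber can be found where the monomials of $f$ are
positive. We impose this only on the dominant monomials. Instead of a
deformation lemma and a spectral sequence, we use a unimodular matrix
of intersection numbers to see that the cycles generate. The shape of
the answer is suggested by toric mirror symmetry. The Remarks
\ref{t5.2} discuss these sources.

Section \ref{c2} studies $R$ and $\chi$. Section \ref{c3} constructs
the cycles and computes their intersection numbers. Section \ref{c4}
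determines the rank of a relative homology group which surjects onto
$H_{Mil}$. Section \ref{c5} puts these results together and gives
examples.

\section{Algebraic results}\label{c2}

\noindent
We fix $\Gamma$, $\TT$, $V$ and $\lambda$ as in Definition \ref{t1.1}.
The cones over the simplices of $\TT$ form a simplicial fan with
support $\R^n_{\geq0}$. The aim of this section is Lemma \ref{t2.4},
which gives a basis of $R$ and a dual system in $\bbb$.

\begin{notations}\label{t2.1}
The letters $\sigma,\rho,\kappa$ denote maximal simplices. The symbol
$[...]$ is $1$ if the enclosed condition holds and $0$ otherwise.

Choose $\xi\in\R^n_{>0}$ which lies on no hyperplane spanned by $n-1$
elements of $V$. Write $\xi=\sum_{v\in\sigma}\xi^\sigma_v\cdot v$. All
$\xi_v^\sigma$ are nonzero. Put
$$\sigma^+:=\{v\in\sigma\,|\,\xi^\sigma_v>0\},\qquad
\sigma^-:=\{v\in\sigma\,|\,\xi^\sigma_v<0\}.$$
The group $\Z^\sigma/\{\iota(m)|_\sigma\,|\,m\in\Z^n\}$ has order
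$|\det\sigma|$. Choose a system of representatives
$\RR_\sigma\subset\Z^\sigma\subset\Z^V$, and define
\begin{equation}\label{2.1}
r_{\sigma,a}:=y^au_{\sigma^-},\qquad p_{\sigma,a}:=y^{-a}u_{\sigma^+}
\qquad\textup{for }a\in\RR_\sigma.
\end{equation}
The number of pairs $(\sigma,a)$ is $\nu:=\sum_\sigma|\det\sigma|$.
This is $n!$ times the volume of the region below $\Gamma$.
\end{notations}

\begin{lemma}\label{t2.2}
(a) For each $\tau\in\TT$ there is exactly one $\sigma$ with
$\sigma^-\subset\tau\subset\sigma$.

(b) Each $\sigma^+$ is interior. So $p_{\sigma,a}\in\bbb$.

(c) Let $\rho\neq\sigma$. If $\sigma^-\subset\rho$ then
$\lambda_\rho(\xi)<\lambda_\sigma(\xi)$. If $\sigma^+\subset\rho$ then
$\lambda_\rho(\xi)>\lambda_\sigma(\xi)$.
\end{lemma}

{\bf Proof:}
(a) For all small $t>0$, the point $\sum_{v\in\tau}v+t\xi$ lies in the
interior of one and the same maximal cone of the fan. This is the cone
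over $\sigma$ if and only if $\tau\subset\sigma$ and $\xi_v^\sigma>0$
for all $v\in\sigma-\tau$.

(b) All coordinates of
$\sum_{v\in\sigma^+}\xi^\sigma_vv=\xi+\sum_{v\in\sigma^-}|\xi_v^\sigma|v$
are positive.

(c) This follows from \eqref{1.1} and
$$\lambda_\sigma(\xi)-\lambda_\rho(\xi)
=\sum_{v\in\sigma-\rho}\xi^\sigma_v\cdot(\lambda(v)-\lambda_\rho(v)).
\eqno\Box$$

\begin{lemma}\label{t2.3}
(a) For $a\in\Z^V$ and $A\subset V$,
\begin{equation}\label{2.2}
\eps(y^au_A)=\sum_{\sigma\supset A}\ \prod_{v\in A}[a_v=0]
\prod_{v\in\sigma^--A}\bigl(-[a_v>0]\bigr)
\prod_{v\in\sigma^+-A}[a_v\leq0].
\end{equation}

(b) For $p\in\bbb$, only finitely many numbers
$\eps(y^{\iota(m)}p)$ with $m\in\Z^n$ are nonzero.

(c) $\chi(pr)=0$ for $p\in\bbb$ and $r\in\aaa$. In particular,
$\chi(p\,\oooo q)$ for $p,q\in\bbb$ depends only on the classes of $p$
and $q$ in $H_\TT$.
\end{lemma}

{\bf Proof:}
(a) For $A=\emptyset$, split the sum which defines $\eps(y^a)$ into the
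intervals of Lemma \ref{t2.2} (a). Multiplication by $1-y_v$ replaces a
function $g(a_v)$ by $g(a_v)-g(a_v+1)$. This turns both $-[a_v>0]$ and
$[a_v\leq0]$ into $[a_v=0]$, and it kills the summands with
$v\notin\sigma$.

(b) We can suppose $p=y^au_A$ with $A$ interior. Let
$\eps(y^{\iota(m)}p)\neq0$. By \eqref{2.2}, $\langle v,m\rangle=-a_v$
for $v\in A$, and there is a $\sigma$ with
$\xi^\sigma_v(a_v+\langle v,m\rangle)\leq0$ for all $v\in\sigma$. So
$$\langle\xi,m\rangle=-\sum_{v\in\sigma}\xi_v^\sigma a_v
-\sum_{v\in\sigma}|\xi_v^\sigma|\cdot|a_v+\langle v,m\rangle|
\leq C-c\|m\|,$$
with constants $C,c>0$ which do not depend on $m$. As $A$ is interior,
for a suitable large $k$ the vector $\xi':=k\sum_{v\in A}v-\xi$ is also
a possible choice in the Notations \ref{t2.1}. The map $\eps$ does not
depend on this choice, so also $\langle\xi',m\rangle\leq C'-c'\|m\|$.
As $\langle\xi+\xi',m\rangle=-k\sum_{v\in A}a_v$, the vector $m$ is
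bounded.

(c) By its definition, $\chi$ is invariant under multiplication by
$y^{\iota(m)}$. If $A\notin\TT$, then $\eps$ vanishes on the ideal
$(u_A)$, by \eqref{2.2}.\hfill$\Box$

\begin{lemma}\label{t2.4}
(a) The $\nu\times\nu$ matrix with entries
$\chi(p_{\rho,b}\,r_{\sigma,a})$ has determinant $1$.

(b) The classes of the elements $r_{\sigma,a}$ form a $\Z$-basis of $R$.

(c) $\aaa=\{r\in P\,|\,\chi(pr)=0\textup{ for all }p\in\bbb\}$.
\end{lemma}

{\bf Proof:}
(a) The product $p_{\rho,b}\,r_{\sigma,a}$ is a multiple of
$u_{\rho^+\cup\sigma^-}$. By \eqref{2.2}, the entry vanishes unless
$\rho^+\cup\sigma^-$ lies in some maximal simplex $\kappa$. In that
case Lemma \ref{t2.2} (c) gives
$\lambda_\rho(\xi)\leq\lambda_\kappa(\xi)\leq\lambda_\sigma(\xi)$, and
$\lambda_\rho(\xi)=\lambda_\sigma(\xi)$ only if $\rho=\sigma$.
For $\rho=\sigma$, formula \eqref{2.2} shows that the entry
$\chi(y^{a-b}u_\sigma)$ is the number of $m\in\Z^n$ with
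$\iota(m)|_\sigma=b-a$. This number is $[a=b]$. So the matrix is
triangular with diagonal entries $1$ if the simplices are ordered by
the values $\lambda_\sigma(\xi)$.

(b) and (c) Let $R_{<\sigma}\subset R$ be the ideal generated by all
$u_{\rho^-}$ with $\lambda_\rho(\xi)<\lambda_\sigma(\xi)$. Consider
$v\notin\sigma$ and $A:=\sigma^-\cup\{v\}$. If $A\notin\TT$, then
$u_A=0$ in $R$. Otherwise $\rho^-\subset A\subset\rho$ for some
$\rho\neq\sigma$, and $\lambda_\rho(\xi)<\lambda_\sigma(\xi)$ by Lemma
\ref{t2.2} (c). In both cases
$(1-y_v)u_{\sigma^-}=u_A\in R_{<\sigma}$. Together with the relations
$y^{\iota(m)}=1$, this shows
$$R\cdot u_{\sigma^-}\subset
\sum_{a\in\RR_\sigma}\Z\cdot r_{\sigma,a}+R_{<\sigma}.$$
By induction on $\lambda_\sigma(\xi)$, all ideals $R\cdot u_{\sigma^-}$
lie in the $\Z$-span of the elements $r_{\rho,a}$. By Lemma \ref{t2.2}
(a), $\sigma^-=\emptyset$ for one $\sigma$. So these elements span $R$.
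Now (b) and (c) follow from (a) and Lemma \ref{t2.3} (c).\hfill$\Box$

\section{Graphs, chains and cycles}\label{c3}

\noindent
We keep the data of section \ref{c2} and choose a particular polynomial
with the diagram $\Gamma$. From now on homology has coefficients in
$\Z$. For $T>0$ and $c'\in[1,2]^V$ consider
\begin{equation}\label{3.1}
f:=\sum_{v\in V}c_vx^v\qquad\textup{with }c_v:=c'_v\,e^{-T\lambda(v)}.
\end{equation}
For $r\in\R^n_{\geq0}-\{0\}$ put
$$M(r):=\max_{v\in V}c_vr^v,\qquad
w_v(r):=\frac{c_vr^v}{M(r)}\in[0,1].$$
Here $M(r)>0$ because $\Gamma$ is convenient. Finally, put
$\delta:=\frac{1}{4|V|}$.

\begin{lemma}\label{t3.1}
Let $T$ be large. Then for any $c'$ and any $r$ with $M(r)\leq1$ the
set $\{v\,|\,w_v(r)\geq\delta\}$ is a simplex of $\TT$.
\end{lemma}

{\bf Proof:}
Let $A\subset V$ with $A\notin\TT$. Write
$\sum_{v\in A}v=\sum_{v\in\sigma}\beta_vv$ with a maximal simplex
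$\sigma$ and $\beta_v\geq0$. As $A\not\subset\sigma$, \eqref{1.1} gives
$$\gamma_A:=\sum_{v\in A}\lambda(v)-\sum_{v\in\sigma}\beta_v\lambda(v)
=\sum_{v\in A}(\lambda(v)-\lambda_\sigma(v))>0.$$
The linear form which is $1$ on $\sigma$ is at least $1$ on $\Gamma$.
So $\sum_v\beta_v\geq|A|$, and
$$\prod_{v\in A}c_vr^v\leq2^{|A|}e^{-T\gamma_A}
\prod_{v\in\sigma}(c_vr^v)^{\beta_v}
\leq2^{|A|}e^{-T\gamma_A}M(r)^{|A|}.$$
For large $T$ this gives $\prod_{v\in A}w_v(r)<\delta^{|A|}$. So
$w_v(r)<\delta$ for some $v\in A$.\hfill$\Box$

\begin{notations}\label{t3.2}
Fix $T$ as in Lemma \ref{t3.1}. By Bertini's theorem a generic
polynomial with exponents in $V$ is nondegenerate, so we can fix $c'$
such that $f$ is nondegenerate. Then choose the radius of $\Sph$ so
small that it is a Milnor radius for the restrictions of $f$ to all
coordinate subspaces, and that $M\leq1$ on the spherical simplex
$$\Delta:=\Sph\cap\R^n_{\geq0}.$$
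Its interior is called $\Delta^\circ$. Put
$$U_\phi:=\{x\in\Sph\,|\,\Ree(e^{-2\pi i\phi}f(x))>0\},\quad
\Sph^*:=\Sph\cap(\C^*)^n,\quad U_0^*:=U_0\cap\Sph^*.$$
The set $U_\phi$ is the part of the Milnor fibration over an open half
circle. So $F_\phi\subset U_\phi$ is a homotopy equivalence, and we
identify $H_{Mil}=H_{n-1}(U_0)$. The sets $U_0$ and $U_{1/2}$ are
disjoint. The map
$$\pi:\Delta\times\R^n\to\Sph,\quad
(r,\theta)\mapsto(r_1e^{2\pi i\theta_1},...,r_ne^{2\pi i\theta_n}),$$
restricts to the universal covering $\Delta^\circ\times\R^n\to\Sph^*$.

We orient $\Delta$ and $\Gamma$ by radial projection to the unit
sphere in $\R^n$. A vertex $v$ is {\it dominant} at $r\in\Delta$ if
$w_v(r)\geq2\delta$.
\end{notations}

\begin{lemma}\label{t3.3}
There are smooth maps $\theta_v:\Delta\to\R^n$ for $v\in V$ with
\begin{align}
\langle v',\theta_v(r)\rangle&=[v'=v]
&&\textup{if }v'\textup{ is dominant at }r,\label{3.2}\\
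\theta_v(r)&=0&&\textup{if }w_v(r)\leq\delta.\label{3.3}
\end{align}
\end{lemma}

{\bf Proof:}
Both conditions are affine in $\theta_v(r)$. Because of partitions of
unity, it is enough to solve them near each point $r_0$. If
$w_v(r_0)<2\delta$, then $0$ is a solution near $r_0$. Otherwise
\eqref{3.3} is empty near $r_0$. The set
$\{v'\,|\,w_{v'}(r_0)\geq\delta\}$ contains all vertices which are
dominant near $r_0$, and it is linearly independent by Lemma
\ref{t3.1}. So \eqref{3.2} has a constant solution near $r_0$.
\hfill$\Box$

\bigskip
For $a\in\R^V$ define
$$\theta_a:=\sum_{v\in V}a_v\theta_v,\qquad
z_a:\Delta\to\Sph,\quad z_a(r):=\pi(r,\theta_a(r)).$$
If $v$ is dominant at $r$, the monomial $c_vx^v$ takes at $z_a(r)$ the
value $M(r)w_v(r)e^{2\pi ia_v}$. One of the numbers $w_v(r)$ is $1$,
and those of the nondominant vertices add up to at most $\frac12$.
Therefore
\begin{equation}\label{3.4}
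z_{a+\phi\one}(\Delta)\subset U_\phi\qquad
\textup{for }a\in\Z^V\textup{ and }\phi\in\R.
\end{equation}

The next lemma combines such maps to cycles. At each point of
$\paa\Delta$, each interior simplex $A\in\TT$ has a vertex $v$ with
$w_v=0$. So we can fix a triangulation of $\Delta$ with the following
property.
\begin{equation}\label{3.5}
\begin{array}{l}
\textup{If a simplex }D\textup{ of it meets }\paa\Delta
\textup{ and }A\in\TT\textup{ is interior,}\\
\textup{then }w_v\leq\delta\textup{ on }D\textup{ for some }v\in A.
\end{array}
\end{equation}
Let $\langle\Delta\rangle$ be its fundamental singular chain. For
$B\subset V$ let $\one_B\in\Z^V$ be the characteristic function of $B$.
A family of continuous maps $g_a:\Delta\to X$, $a\in\Z^V$, to a space
$X$ is called {\it admissible} if $g_a(r)=g_{a+\one_{\{v\}}}(r)$
whenever $w_v(r)\leq\delta$. For $p=\sum_ap_ay^a\in P$ we then put
$$g(p):=\sum_ap_a\cdot(g_a)_\#\langle\Delta\rangle.$$

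\begin{lemma}\label{t3.4}
Let $p\in\bbb$. In $g(p)$, all terms from simplices $D$ which meet
$\paa\Delta$ cancel. The chain $g(p)$ is a cycle. Its class in
$H_{n-1}(X)$ does not change under a homotopy through admissible
families.
\end{lemma}

{\bf Proof:}
We can suppose
$p=y^au_A=\sum_{B\subset A}(-1)^{|B|}y^{a+\one_B}$ with $A$ interior.
Let $D$ meet $\paa\Delta$, and choose $v\in A$ by \eqref{3.5}. Then the
terms of $B$ and $B\cup\{v\}$, for $v\notin B$, cancel on $D$. This
applies to all simplices of $\paa\langle\Delta\rangle$, and also to the
prisms over them which arise from a homotopy.\hfill$\Box$

\begin{definition}\label{t3.5}
Let $p\in\bbb$.

(a) By \eqref{3.3}, the family $(z_{a+\phi\one})_{a\in\Z^V}$ is
admissible. By \eqref{3.4}, it gives a cycle $Z_\phi(p)$ in $U_\phi$.

(b) The admissible family $r\mapsto(r,\theta_a(r))$ gives an
$(n-1)$-cycle in the contractible space $\Delta^\circ\times\R^n$.
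Choose a chain $\www W(p)$ in this space whose boundary is this cycle.
Then $\pi_\#\www W(p)$ has the boundary $Z_0(p)$. Its class
$$W(p)\in H_n(\Sph^*,U_0^*)$$
does not depend on the choice and is additive in $p$.

(c) For $b\in\Z^V$ put $Y_b:=z_{b+\frac12\one}(\Delta^\circ)$. This is
an oriented submanifold of dimension $n-1$ which is closed in $\Sph^*$.
By \eqref{3.4} it does not meet $U_0^*$. So the intersection number
with $Y_b$ is a linear form on $H_n(\Sph^*,U_0^*)$.
\end{definition}

\begin{theorem}\label{t3.6}
There is a sign $\eta$ which depends only on $n$ such that
\begin{equation}\label{3.6}
W(p)\cdot Y_b=\eta\cdot\chi(y^{-b}p)\qquad
\textup{for }p\in\bbb\textup{ and }b\in\Z^V.
\end{equation}
\end{theorem}

{\bf Proof:}
We can suppose $p=y^{a_0}u_A$ with $A$ interior. The preimage of $Y_b$
in $\Delta^\circ\times\R^n$ is the disjoint union of the graphs of the
maps $\theta_{b+\frac12\one}-m$ for $m\in\Z^n$. So $W(p)\cdot Y_b$ is
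the sum of the intersection numbers of $\www W(p)$ with these graphs.

Fix $m$. The graph is the zero set of the submersion
$(r,\theta)\mapsto\theta-\theta_{b+\frac12\one}(r)+m$. So its
intersection number with $\www W(p)$ is, up to a sign which depends
only on $n$, the winding number around $0\in\R^n$ of the cycle $g(p)$,
where
$$g_a:=\theta_a-\theta_{b+\frac12\one}+m.$$
It is enough to show that this winding number is
\begin{equation}\label{3.7}
(-1)^n\cdot\eps(y^{\iota(m)-b}p).
\end{equation}
We replace $g(p)$ in two steps by a piecewise linear cycle, and then we
count its crossings with a ray.

\medskip
{\it Step 1.} Write
$\alpha(a):=a-b-\frac12\one+\iota(m)\in(\frac12+\Z)^V$. By \eqref{3.2},
\begin{equation}\label{3.8}
\langle v,g_a(r)\rangle=\alpha(a)_v\neq0
\qquad\textup{if }v\textup{ is dominant at }r.
\end{equation}
Let $t_v(r)$ be the numbers $\max(0,w_v(r)-2\delta)$, rescaled so that
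their sum is $1$. By Lemma \ref{t3.1} they define a continuous map
$$\psi:\Delta\to\Gamma,\qquad\psi(r):=\sum_vt_v(r)\,v.$$
Let $G_a:\Gamma\to\R^n-\{0\}$ be the map which is affine on each
simplex of $\TT$ and sends each vertex $v$ to $\alpha(a)_v\cdot v$.
By \eqref{3.8},
$$\langle G_a(\psi(r)),g_a(r)\rangle=\sum_vt_v(r)\,\alpha(a)_v^2>0.$$
So the straight homotopy from $g_a$ to $G_a\circ\psi$ avoids $0$. It
runs through admissible families. By Lemma \ref{t3.4}, $g(p)$ is
homologous in $\R^n-\{0\}$ to $\Theta(\psi_\#\langle\Delta\rangle)$,
where $\Theta$ is the map of singular chain complexes
$$\Theta:=\sum_{B\subset A}(-1)^{|B|}(G_{a_0+\one_B})_\#:
C_*(\Gamma)\to C_*(\R^n-\{0\}).$$

{\it Step 2.} Let $\Gamma_v$ be the union of the simplices of $\TT$
which do not contain $v$. The map $\Theta$ vanishes on
$C':=\sum_{v\in A}C_*(\Gamma_v)$. As the $\Gamma_v$ are subcomplexes,
$C_*(\Gamma)/C'$ computes the homology of the pair
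$(\Gamma,\bigcup_{v\in A}\Gamma_v)$. As $A$ is interior,
$\bigcup_{v\in A}\Gamma_v$ contains $\paa\Gamma$.

Let $\langle\Gamma\rangle$ be the sum of the oriented maximal simplices
of $\TT$. It is a cycle modulo $C'$. By \eqref{3.5}, the same holds for
$\psi_\#\langle\Delta\rangle$. If $r_j=0$, then $\psi(r)_j=0$. So the
segments from $r$ to $\psi(r)$ show that $\psi$ is homotopic to the
radial projection as a map
$(\Delta,\paa\Delta)\to(\Gamma,\paa\Gamma)$. Thus
$\psi_\#\langle\Delta\rangle$ and $\langle\Gamma\rangle$ have the same
class in $H_{n-1}(\Gamma,\paa\Gamma)$, hence also in the homology of
$C_*(\Gamma)/C'$. So $g(p)$ is homologous to
$$\Theta(\langle\Gamma\rangle)=\sum_ap_a\cdot(G_a)_\#\langle\Gamma\rangle.$$

{\it Step 3.} Consider the ray $\R_{>0}\cdot(-\xi)$, with $\xi$ as in
the Notations \ref{t2.1}. It meets the image under $G_a$ of a maximal
simplex $\sigma$ if and only if $\alpha(a)_v$ is positive for
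$v\in\sigma^-$ and negative for $v\in\sigma^+$. Then it meets it
transversally in an inner point, with the sign
$$\prod_{v\in\sigma}\sign\alpha(a)_v=(-1)^n(-1)^{|\sigma^-|}.$$
Now $\alpha(a)_v>0$ if and only if $(a-b+\iota(m))_v>0$. By \eqref{2.2}
for the empty set, the signed number of crossings of
$(G_a)_\#\langle\Gamma\rangle$ with the ray is
$(-1)^n\eps(y^{a-b+\iota(m)})$. Summation over $a$ gives \eqref{3.7}.
\hfill$\Box$

\section{An exact sequence and Kouchnirenko's formula}\label{c4}

\noindent
We keep the polynomial $f$ and the Notations \ref{t3.2}. For
$\emptyset\neq J\subset N$, the restriction $f_J$ of $f$ to
$\C^J\subset\C^n$ is nondegenerate with the convenient diagram
$\Gamma\cap\R^J$. Let $\mu_J$ be its Milnor number, and let $\nu_J$ be
$|J|!$ times the volume of the region below $\Gamma\cap\R^J$. Put
$\mu_\emptyset:=\nu_\emptyset:=1$. Kouchnirenko's theorem
\cite[Th\'eor\`eme I]{Ko76} says
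$$\mu_J=\sum_{J'\subset J}(-1)^{|J-J'|}\,\nu_{J'}.$$
M\"obius inversion gives
\begin{equation}\label{4.1}
\sum_{J\subset N}\mu_J=\nu_N=\nu.
\end{equation}

\begin{lemma}\label{t4.1}
The group $H_n(\Sph^*,U_0^*)$ is free of rank $\nu$. The composition
$$H_n(\Sph^*,U_0^*)\stackrel{\paa}{\longrightarrow}H_{n-1}(U_0^*)
\longrightarrow H_{n-1}(U_0)=H_{Mil}$$
is surjective.
\end{lemma}

{\bf Proof:}
Let $U:=\R_{>0}\cdot U_0\subset\C^n$ be the open cone over $U_0$. For
$K\subset J\subset N$ put
\begin{align*}
X_{J,K}&:=\{x\in\C^J\,|\,x_k\neq0\textup{ for all }k\in K\},\\
\HH_i(J,K)&:=H_i(X_{J,K},X_{J,K}\cap U).
\end{align*}
We show by induction on $|K|$ that $\HH_i(J,K)=0$ for $i\neq|J|$, and
that $\HH_{|J|}(J,K)$ is free of rank
$\sum_{J-K\subset J'\subset J}\mu_{J'}$.

Let $K=\emptyset$. If $J=\emptyset$, we have the homology of a point.
Otherwise $\HH_i(J,\emptyset)$ is the reduced homology in degree $i-1$
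of the Milnor fiber of $f_J$. This fiber has the homotopy type of a
bouquet of $\mu_J$ spheres of dimension $|J|-1$ \cite{Mi68}.

For the induction step let $j\in J-K$. Write $X:=X_{J,K}$ and
$Y:=X_{J-\{j\},K}$. Then $X=Y\times\C$ and $X-Y=X_{J,K\cup\{j\}}$. The
open set $X':=(X-Y)\cup(X\cap U)$ satisfies
$$(X,X')=(Y,Y\cap U)\times(\C,\C^*).$$
So $H_i(X,X')\cong\HH_{i-2}(J-\{j\},K)$. By excision,
$H_i(X',X\cap U)\cong\HH_i(J,K\cup\{j\})$. By the induction hypothesis,
the long exact sequence of the triple $(X,X',X\cap U)$ reduces to
\begin{equation}\label{4.2}
0\to\HH_{|J|-1}(J-\{j\},K)\to\HH_{|J|}(J,K\cup\{j\})
\to\HH_{|J|}(J,K)\to0,
\end{equation}
and it shows $\HH_i(J,K\cup\{j\})=0$ for $i\neq|J|$. This completes the
induction.

Now $\HH_n(N,N)=H_n(\Sph^*,U_0^*)$ has rank $\nu$ by \eqref{4.1}. The
surjections in \eqref{4.2} are induced by inclusions. For $J=N$ they
compose to the map $\HH_n(N,N)\to\HH_n(N,\emptyset)=H_{n-1}(U_0)$ in
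the lemma.\hfill$\Box$

\begin{theorem}\label{t4.2}
The classes $W(p_{\sigma,a})$ form a $\Z$-basis of
$H_n(\Sph^*,U_0^*)$. The classes of the cycles $Z_0(p_{\sigma,a})$
generate $H_{Mil}$.
\end{theorem}

{\bf Proof:}
The classes $W(p_{\rho,b})$ define a map $\Z^\nu\to H_n(\Sph^*,U_0^*)$.
By Theorem \ref{t3.6}, for each $r\in P$ a suitable integer combination
of the submanifolds $Y_b$ gives a linear form on $H_n(\Sph^*,U_0^*)$
which takes the value $\chi(pr)$ on $W(p)$. The elements $r_{\sigma,a}$
thus define a map $H_n(\Sph^*,U_0^*)\to\Z^\nu$. By Lemma \ref{t2.4} (a),
the composition of the two maps has determinant $1$. The group in the
middle is free of rank $\nu$, so both maps are isomorphisms. The second
statement follows from the surjectivity in Lemma \ref{t4.1}.
\hfill$\Box$

\section{Proof of the main result}\label{c5}

\noindent
First we prove Theorem \ref{t1.3} for the polynomial $f$ in
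\eqref{3.1}. Define
$$\Phi:\bbb\to H_{Mil},\qquad
\Phi(p):=\textup{the class of }Z_0(p).$$
By Theorem \ref{t4.2}, this map is surjective.

The cycles $Z_\phi(p)\subset U_\phi$ depend continuously on $\phi$. So
$Z_\phi(p)$ represents the parallel transport $\Phi(p)_\phi$. By
definition $Z_1(p)=Z_0(y^\one p)$. Therefore
\begin{equation}\label{5.1}
h_{Mil}(\Phi(p))=\Phi(y^\one p).
\end{equation}

Let $p\in\bbb$ and $q=\sum_bq_by^b\in\bbb$. Up to a sign which depends
only on $n$, $L(\Phi(p),\Phi(q))$ is the linking number of $Z_0(p)$ and
$Z_{1/2}(q)$. The first cycle is the boundary of the chain
$\pi_\#\www W(p)$ in $\Sph^*$. The second cycle is $\sum_bq_bY_b$, as a
locally finite cycle in $\Sph^*$. So Theorem \ref{t3.6} gives
\begin{equation}\label{5.2}
L(\Phi(p),\Phi(q))=\eta'\sum_bq_b\,\chi(y^{-b}p)
=\eta'\cdot\chi(p\,\oooo q),
\end{equation}
with a sign $\eta'$ which depends only on $n$. To determine it, take
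the diagram of $x_1^2+...+x_n^2$, triangulated by a single maximal
simplex $V$. There \eqref{2.2} shows that $\chi(y^au_V)$ is $1$ if all
$a_v$ are even and $0$ otherwise. So $\chi(u_V\oooo{u_V})=1$, and
$\eta'=1$ by our normalization of $L$.

The form $L$ is nondegenerate, and $\Phi$ is surjective. So by
\eqref{5.2}, $\Phi(p)=0$ if and only if $\chi(p\,\oooo q)=0$ for all
$q\in\bbb$. By Lemma \ref{t2.4} (c), this holds if and only if
$p\in\aaa$. Thus $\Phi$ induces an isomorphism
$$H_\TT=\bbb/(\aaa\cap\bbb)\longrightarrow H_{Mil}.$$
Together with \eqref{5.1} and \eqref{5.2}, this is Theorem \ref{t1.3}
for the polynomial \eqref{3.1}.

For the other germs we use the following known fact. In a
$\mu$-constant family of isolated singularities over a connected base,
all triples $(H_{Mil},h_{Mil},L)$ are isomorphic
\cite[section 2]{He11}. By \cite{Ko76}, being nondegenerate with the
diagram $\Gamma$ is a Zariski open condition on the coefficients on
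$\Gamma$, and all such germs have the same Milnor number. So any two of
them lie in a connected $\mu$-constant family (see also \cite{Ok79}).
Theorem \ref{t1.3} is proved.\hfill$\Box$

\bigskip
{\bf Proof of Corollary \ref{t1.4}:}
(a) Let $g$ be a generic polynomial with exponents in
$\Gamma_w\cap\Z^n$. It is nondegenerate. Its part of weighted degree
$1$ is a generic quasihomogeneous polynomial, so it has an isolated
singularity. All other terms of $g$ have a larger weighted degree. So
$f$ and $g$ are semiquasihomogeneous with the same weights. Such germs
lie in a connected $\mu$-constant family \cite[chapter 12]{AGV85}.

(b) As $f$ is $(\mu+1)$-determined, it is right equivalent to
$f+\sum_jc_jx_j^k$. The diagram of this germ is convenient. A face of
it which contains none of the exponents of the $x_j^k$ is a face of the
diagram of $f$, with the same polynomial. On the other faces,
nondegeneracy holds for generic $c_j$ by Bertini's theorem.

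(c) The Wang sequence and duality identify $H_{n-2}(K)$ with the
cokernel of $h_{Mil}-\textup{id}$ \cite[\S 8]{Mi68}. For $n\geq4$, the
isometry class of the Seifert form is a complete invariant of the
oriented link up to isotopy, by Durfee \cite{Du74} and Kato
\cite{Ka74}.\hfill$\Box$

\begin{examples}\label{t5.1}
(i) For $x_1^{a_1}+...+x_n^{a_n}$ one maximal simplex suffices. Then
$R=\Z[y_1,...,y_n]/(y_1^{a_1}-1,...,y_n^{a_n}-1)$, and $H_\TT$ is the
ideal generated by $\prod_j(1-y_j)$. This is Pham's description
\cite{Ph65}.

\medskip
(ii) Consider
$$f=x_1^{a_1}+...+x_n^{a_n}+x_1^{b_1}\cdots x_n^{b_n}$$
with pairwise coprime $a_j$, $b_j\geq1$, $\gcd(a_j,b_j)=1$ and
$\sum_jb_j/a_j<1$. Call the exponents of these monomials
$v_1,...,v_n,v_0$. The faces of $\Gamma$ are simplices, so they form a
coherent triangulation. The only minimal subset of $V$ which is not a
simplex is $\{v_1,...,v_n\}$. The interior simplices are those which
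contain $v_0$.

Put $q_0:=a_1\cdots a_n$ and $q_j:=b_jq_0/a_j$. Up to sign these are
the maximal minors of $\iota$, and their greatest common divisor is
$1$. So $\Z^V/\iota(\Z^n)\cong\Z$, and
$$R=\Z[t^{\pm1}]/(\Pi),\quad\Pi:=\prod_{j=1}^n(1-t^{q_j}),\quad
y_{v_j}=t^{q_j},\quad y_{v_0}=t^{-q_0}.$$
The ideal $H_\TT$ is generated by $u:=1-t^{-q_0}$. With
$s:=q_1+...+q_n$ we obtain
$$H_{Mil}\cong\Z[t]\Big/\Bigl(\frac{\Pi}{\gcd(\Pi,1-t^{q_0})}\Bigr),
\qquad h_{Mil}=t^{s-q_0}.$$
Let $d(k)$ be the number of solutions in $\Z^n_{\geq0}$ of
$\sum_{j=1}^nq_jk_j=k$. Then \eqref{1.2} gives
$\chi(t^ku)=e(k):=d(-k)+(-1)^{n-1}d(k-s)$. So in the basis
$u,tu,...,t^{\mu-1}u$ the Seifert form has the Toeplitz matrix
$$L(t^iu,t^ju)=e(i-j)-e(i-j+q_0).$$
\end{examples}

\begin{remarks}\label{t5.2}
(i) Cooper \cite{Co82} and Hertling and Mase \cite{HM22a} work with the
set of points in $\Sph$ at which all monomials of a cycle type
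polynomial are nonnegative. The maps $z_a$ are a substitute for this
set when the monomials are not algebraically independent. The proper
subsets of the monomials of a cycle type polynomial which involve all
variables correspond to their thick sets. In general the interior
simplices take this role. Skeleta of affine hypersurfaces which come
from triangulations were constructed in \cite{RSTZ14}.

\medskip
(ii) Theorem \ref{t1.3} can be read as a mirror statement, although the
proof uses no mirror symmetry. The presentation of $R$ is that of
Borisov and Horja \cite{BH06} for the Grothendieck ring of the toric
stack of the fan over $\TT$. There $u_A$ is the class of an orbit
closure, which is compact if $A$ is interior, $y^\one$ is the canonical
bundle, and $\chi$ is the Euler characteristic.

The idea of matching line bundles with graphs like $z_a$ is taken from
toric mirror symmetry, see Abouzaid \cite{Ab09}. Iritani \cite{Ir09}
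identified the Lefschetz thimbles of the mirror Laurent polynomial of a
compact weak Fano toric orbifold with its $K$-group. Pairings with
$K$-groups with compact support are studied in \cite{BH15}. These works
concern functions on a torus. What we add is the passage to a
singularity at $0\in\C^n$, to its Milnor lattice and to its Seifert
form.

\medskip
(iii) The ideal $H_\TT$ is a multiplicative and integral analogue of
the local face module of Stanley \cite{St92}. Stapledon \cite{Sp17}
expressed the complex monodromy by local $h$-polynomials. Lemma
\ref{t2.2} is the usual shelling of a coherent triangulation, and
\eqref{2.2} is a form of the Lawrence--Varchenko decomposition
\cite{La91}.

\medskip
(iv) Theorem \ref{t1.3} does not provide a distinguished basis of
vanishing cycles. For plane curves such bases are given by the method
of A'Campo \cite{AC75} and Gusein-Zade \cite{GZ74}, and Gabrielov
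\cite{Ga79} gave an inductive method which uses polar curves.
Corollary \ref{t1.4} (a) describes $(H_{Mil},h_{Mil},L)$ for every
weight system by generators and relations. We do not treat here the
decomposition of $(H_{Mil},h_{Mil})$ into cyclic modules which Orlik
proposed in \cite{Or72}.
\end{remarks}

\end{document}
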